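\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bRic}{\overline{\Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[First Betti number of index one hypersurfaces]{First Betti number of index one hypersurfaces of nonnegatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

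\begin{abstract}
The first Betti number of closed hypersurfaces of index one is bounded independently of the ambient metric. In a closed manifold of nonnegative sectional curvature, smooth minimal boundaries realizing the min-max width, and smooth isoperimetric boundaries, have first Betti number at most a constant that depends only on the dimension. In ambient dimension four a universal bound holds for every closed connected two-sided immersed hypersurface of index one, and nonnegative $2$-intermediate Ricci curvature suffices. For positive Ricci curvature this last statement is known to be false.
\end{abstract}

\maketitle

\section{Introduction}

A closed hypersurface of a positively curved manifold which is nearly stable should have simple topology. The first case to examine is index one, because it contains the hypersurfaces produced by one-parameter min-max and the solutions of the isoperimetric problem. In dimension three the answer is known. Completing work of several authors, A.~Ros \cite{Ros} proved that, in an orientable three-manifold of nonnegative Ricci curvature, closed orientable minimal surfaces of index one and volume-preserving stable surfaces have genus at most three. R.~Caniato \cite{Can} recently obtained, for positive Ricci curvature, a bound on the genus that is linear in the index with a universal constant.

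In higher dimensions the natural substitute for the genus is the first Betti number $b_1$. It was bounded in terms of the index by A.~Savo \cite{Savo} in round spheres, by L.~Ambrozio, A.~Carlotto and B.~Sharp \cite{ACS} in rank one symmetric spaces and suitably pinched submanifolds of Euclidean space, and by T.~Kajigaya and K.~Kunikawa \cite{KK} in compact semisimple symmetric spaces. For a general metric in dimension at most seven, A.~Song \cite{Song} bounded all the Betti numbers, with a constant depending on the metric and on the area.

A folklore conjecture (see \cite[Section 8]{Neves} and \cite{MRS}) predicted a bound with no dependence on the metric: a closed two-sided minimal hypersurface of index one in an $(n+1)$-manifold of positive Ricci curvature should satisfy $b_1\le C(n)$. D.~Maximo, P.~Reiser and D.~Semola \cite{MRS} disproved it for every $n\ge3$. This leaves the same question for nonnegative \emph{sectional} curvature, the hypothesis under which M.~Gromov \cite{Gro} bounded the Betti numbers of the ambient manifold. That question is the subject of this paper. No upper curvature bound and no lower volume bound will be assumed, so curvature estimates and compactness theorems are not available.

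Section~\ref{sec:ambient} collects the inequalities which survive in this generality. In Section~\ref{sec:index-one} we introduce min-max and isoperimetric hypersurfaces and estimate their area in balls. The main result about them, Corollary~\ref{cor:main}, is the following.
\begin{quote}
{\it Let $M^{n+1}$, $n\geq3$, be a closed manifold of nonnegative sectional curvature. If $\Sigma$ is a smooth minimal boundary whose area is the min-max width of $M$, or the smooth boundary of an isoperimetric region, then $b_1(\Sigma)\le C(n)$.}
\end{quote}
It is deduced from Theorem~\ref{thm:density}, which applies to any constant mean curvature hypersurface of index one with bounded density. In dimension four the density plays no role, and Theorem~\ref{thm:four} answers the question completely.
\begin{quote}
{\it There is a universal constant $C$ such that every closed connected two-sided immersed hypersurface of index one in a four-manifold of nonnegative sectional curvature satisfies $b_1\le C$.}
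\end{quote}
For arbitrary index one hypersurfaces in ambient dimension at least five we do not settle the question. Nor do we treat the singular hypersurfaces that may occur from dimension eight on.

In using harmonic vector fields we follow the paper of F.~Torralbo and F.~Urbano \cite{TU} on the Berger spheres. There the second variation is summed over test functions supplied by the Tai embedding \cite{Tai} of a projective space. These are the coordinates of the surface, balanced as in Li and Yau \cite{LY}, and the coordinates of its harmonic vector fields, as in \cite{Ros,Savo}. Our ambient manifolds have no useful embedding, but our argument has a similar step: we apply the Tai map to the harmonic fields themselves (see the appendix). We balance the resulting map and average over its linear coordinates, truncated at a high level. If $b_1$ is large, this produces a function with very small support and moderate energy, which a Faber--Krahn inequality forbids. The truncation is borrowed from the proofs of higher order Cheeger inequalities for graphs \cite{LOT,LRTV}.

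\section{Manifolds with nonnegative curvature}\label{sec:ambient}

In Sections \ref{sec:ambient}--\ref{sec:betti}, $M^{n+1}$, $n\ge3$, is a closed connected Riemannian manifold of nonnegative sectional curvature and diameter $\delta_M$. Its open balls are written $B_r(x)$. We write $|\cdot|$ for the volume of subsets of $M$ or of a hypersurface, and $P$ for the perimeter. The letters $c,C$ denote positive constants depending only on $n$, unless other parameters are mentioned. Since $M$ may be collapsed, areas will be compared with
\[
v(x,r)=\frac{|B_r(x)|}{\min\{r,\delta_M\}}
\]
instead of $r^n$.

\begin{lemma}\label{lm:balls}
For $t\ge1$ and $0<s\le r$,
\[
v(x,tr)\le t^{n+1}v(x,r),\qquad P(B_s(x))\le Cv(x,r).
\]
\end{lemma}

\begin{proof}
The Bishop--Gromov theorem gives the first inequality, and also $P(B_s(x))\le(n+1)v(x,s)$. It remains to prove $v(x,s)\le Cv(x,r)$. Put $R=\frac12\min\{r,\delta_M\}$. The case $s\ge R/2$ is clear. If $s<R/2$, take $y$ at distance $R$ from $x$. Then $B_s(x)\subset B_{R+s}(y)\setminus B_{R-s}(y)$, and Bishop--Gromov at $y$ gives $|B_s(x)|\le C\frac sR|B_{R-s}(y)|\le C\frac sR|B_r(x)|$.
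\end{proof}

Let $\Sigma^n\to M$ be a closed two-sided immersed hypersurface with unit normal $\nu$, shape operator $A=-\overline\nabla\nu$ and mean curvature $H=\tr A$. For $U\subset M$, the preimage of $U$ in $\Sigma$ is denoted by $\Sigma\cap U$. In the next two lemmas we fix $p\in M$ and $K\ge1$, and suppose that
\begin{equation}\label{eq:scale}
0<\rho\le K\delta_M,\qquad |H|\le K/\rho .
\end{equation}
We put $v=v(p,\rho)$ and allow the constants to depend on $K$. The first lemma is a local form of the isoperimetric inequality of S.~Brendle \cite{Bre}, and we recall his argument.

\begin{lemma}\label{lm:iso}
There is $\eps_0>0$ such that every set $D\subset\Sigma\cap B_{2\rho}(p)$ of finite perimeter in $\Sigma$ with $|D|\le\eps_0v$ satisfies
\[
\rho\,P(D)\ge c\,v^{1/n}|D|^{1-1/n}.
\]
\end{lemma}

\begin{proof}
Let $|D|>0$ and $\lambda=P(D)/|D|$. It is enough to show that
\begin{equation}\label{eq:abp}
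v\le C|D|(1+\rho\lambda)^n,
\end{equation}
because for small $\eps_0$ this forces $\rho\lambda\ge1$. By approximation we may take $D$ to be a smooth compact domain in $\Sigma\cap B_{3\rho}(p)$. Passing to the component with least ratio $\lambda$, we may also take it connected.

Solve $\Delta u=\lambda$ on $D$ with outer normal derivative $1$, and put $R=5\rho$. For $q\in B_\rho(p)$, the function $Ru+\frac12d(\cdot,q)^2$ attains its minimum over $D$ at an interior point $x$, since $d(\cdot,q)<4\rho$ on $D$. Hence $q=\Phi_R(x,y)$ for some $|y|<1$, where $\Phi_t(x,y)=\exp_x t(\nabla u+y\nu)$.

Let $J(t)$ be the differential of $\Phi_t$ at such a point, written in the parallel frame generated by $T_x\Sigma\oplus\R\nu$. By the minimizing property, $J(t)$ is invertible for $0<t<R$. The matrix $S=J'J^{-1}$ is symmetric, and $S'+S^2\le0$ by the curvature hypothesis. As $t\to0$, the trace of its tangential block tends to $\lambda-yH$ and its normal entry is asymptotic to $1/t$ (see \cite[Section 4]{Bre}). Riccati comparison for these two quantities gives
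\[
|\det J(R)|\le R\bigl(1+\tfrac Rn(\lambda+\max|H|)\bigr)^n .
\]
The area formula now yields $|B_\rho(p)|\le C\rho|D|(1+\rho\lambda)^n$, and \eqref{eq:abp} follows.
\end{proof}

We need the corresponding Faber--Krahn inequality for functions which do not vanish on the boundary of the ball.

\begin{lemma}\label{lm:FK}
There is $\eps_1>0$ with the following property. If $\phi\ge0$ is a Lipschitz function on $\Sigma$ and $|\{\phi>0\}\cap B_{2\rho}(p)|\le\eps v$ with $\eps\le\eps_1$, then
\[
\int_{\Sigma\cap B_\rho(p)}\phi^2\le C\eps^{2/n}\rho^2\int_\Sigma|\nabla\phi|^2 .
\]
\end{lemma}

\begin{proof}
Consider first a function $f$ with the same support property and $0\le f\le1$. Suppose that $a=|\{f=1\}\cap B_\rho(p)|$ is positive. Put
\[
\psi=\bigl(f-(d(p,\cdot)/\rho-1)_+\bigr)_+,\qquad m(s)=|\{\psi\ge s\}| .
\]
Then $\psi$ vanishes outside $B_{2\rho}(p)$, and $a\le m(s)\le\eps v$ for $0<s\le1$. By Lemma~\ref{lm:iso} and the coarea formula,
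\begin{equation}\label{eq:coarea}
c\,v^{1/n}\le\rho\int_0^1\frac{P(\{\psi>s\})}{m(s)^{1-1/n}}\,ds\le\int_{\{\psi>0\}}\frac{\rho|\nabla f|+1}{m(\psi)^{1-1/n}} .
\end{equation}
The set $\{\psi>0,\ m(\psi)\le t\}$ has measure at most $t$. As $n\ge3$, it follows that
\[
\int_{\{\psi>0\}}m(\psi)^{\frac1n-1}\le n(\eps v)^{1/n},\qquad \int_{\{\psi>0\}}m(\psi)^{\frac2n-2}\le Ca^{\frac2n-1}.
\]
For small $\eps_1$ the first of these terms is absorbed in the left side of \eqref{eq:coarea}. The Cauchy--Schwarz inequality then gives
\[
a\le C(a/v)^{2/n}\rho^2\int_\Sigma|\nabla f|^2\le C\eps^{2/n}\rho^2\int_\Sigma|\nabla f|^2 .
\]
Applying this to $f=\min\{(2^{-k}\phi-1)_+,1\}$, $k\in\mathbb Z$, we get
\[
4^k\,|\{\phi\ge2^{k+1}\}\cap B_\rho(p)|\le C\eps^{2/n}\rho^2\int_{\{2^k<\phi<2^{k+1}\}}|\nabla\phi|^2 ,
\]
and the lemma follows by summing over $k$.
\end{proof}

\section{Hypersurfaces of index one}\label{sec:index-one}

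The Jacobi operator of a closed two-sided hypersurface $\Sigma$ is $\Delta+V$, where $V=|A|^2+\bRic(\nu,\nu)$. Its quadratic form is
\[
\Q(f)=\int_\Sigma|\nabla f|^2-Vf^2 ,
\]
and $\Ind(\Sigma)$ is the index of $\Q$ on all functions. An open set is \emph{stable} if $\Q(f)\geq0$ for every Lipschitz $f$ vanishing outside it. If $\Ind(\Sigma)\le1$, there are no two disjoint unstable sets. We shall use the localization formula
\begin{equation}\label{eq:IMS}
\Q(f)=\sum_i\Q(\chi_if)-\int_\Sigma f^2\sum_i|\nabla\chi_i|^2,\qquad\text{where }\sum_i\chi_i^2=1 .
\end{equation}
We say that $\Sigma$ has \emph{density at most $\Theta$} if
\[
|\Sigma\cap B_r(x)|\le\Theta\,v(x,r)\qquad\text{for all }x\in M,\ r>0 .
\]

\begin{example}[Min-max hypersurfaces]\label{ex:minmax}
The \emph{width} of $M$ is $w(M)=\inf\sup_tP(E_t)$, where the infimum is taken over the $L^1$-continuous paths of sets of finite perimeter from $\emptyset$ to $M$. By a \emph{min-max hypersurface} we mean a smooth minimal boundary $\Sigma=\partial\Omega$ with $|\Sigma|=w(M)$. For instance, if $M$ is simply connected, has positive Ricci curvature and $n+1\le7$, the Almgren--Pitts construction produces one \cite{Zhou}.
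\end{example}

\begin{example}[Isoperimetric hypersurfaces]\label{ex:iso}
An \emph{isoperimetric hypersurface} is the smooth boundary of a region $\Omega$ of least perimeter for its volume. Such regions exist for every volume, and their boundaries are smooth if $n+1\le7$. The mean curvature is constant and $\Q\ge0$ on functions of mean zero.
\end{example}

To estimate the density in Example~\ref{ex:minmax} we use a one-sided minimizing property of parallel sets, analogous to that of mean convex flows \cite{White}.

\begin{lemma}\label{lm:parallel}
Let $\Omega\subset M$ have smooth minimal boundary, and let $d$ be the distance to $\partial\Omega$. If $F\subset\Omega$ has finite perimeter, then $P(F\cap\{d>t\})\le P(F)$ for all $t\ge0$. In particular, $F$ is joined to $\emptyset$ by an $L^1$-continuous path along which the perimeter is at most $P(F)$.
\end{lemma}

\begin{proof}
As $\bRic\ge0$ and $\partial\Omega$ is minimal, $\Delta d\le0$ in $\Omega$ in the sense of distributions. Let $\zeta$ be $1$ on $(-\infty,t]$, $0$ on $[t+h,\infty)$ and linear in between. Testing with $f\zeta(d)$, where $0\le f\in C_c^\infty(\Omega)$, gives
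\[
\frac1h\int_{\{t<d<t+h\}}f\le\int_\Omega\zeta(d)|\nabla f| .
\]
Let $f$ tend to the characteristic function of $F$ in $L^1$ with $\int|\nabla f|\to P(F)$, and then let $h\to0$. By the coarea formula, $\mathcal H^n(F\cap\{d=t\})\le P(F;\{d\le t\})$ for almost every $t$. This proves the inequality for almost every $t$. The level sets of $d$ have measure zero, so the path is $L^1$-continuous, and lower semicontinuity of the perimeter gives the inequality for every $t$.
\end{proof}

\begin{proposition}\label{prop:examples}
Min-max and isoperimetric hypersurfaces have index at most one and density at most $C(n)$.
\end{proposition}

\begin{proof}
Let $\Sigma=\partial\Omega$. Fix $x$ and $r$, write $B_s=B_s(x)$, and put $L=\sup_{s\le r}P(B_s)$. By Lemma~\ref{lm:balls}, the density bound will follow from $|\Sigma\cap B_r|\le2L$.

Suppose that $\Sigma$ is a min-max hypersurface. The sets $(\Omega\setminus B_r)\cup B_s$, $0\le s\le r$, have perimeter at most $|\Sigma|-|\Sigma\cap B_r|+2L$. They join a subset of $\Omega$ to a superset of $\Omega$. Lemma~\ref{lm:parallel}, applied on both sides of $\Sigma$, extends this path to one from $\emptyset$ to $M$ with the same perimeter bound. As $w(M)=|\Sigma|$, we get $|\Sigma\cap B_r|\le2L$.

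The index bound follows from a standard deformation. If $\Ind(\Sigma)\ge2$, choose a first eigenfunction $f_1\ge0$ and an eigenfunction $f_2\perp f_1$, both with $\Q<0$. For small $\eta>0$, the normal graphs of $\eta(f_1\cos\theta+f_2\sin\theta)$, $0\le\theta\le\pi$, have area less than $|\Sigma|$. They bound a path of sets joining a subset and a superset of $\Omega$. Lemma~\ref{lm:parallel} gives $w(M)<|\Sigma|$, a contradiction.

Suppose now that $\Sigma$ is isoperimetric. Then $\Ind(\Sigma)\le1$, because $\Q\ge0$ on a hyperplane. Since $\bRic\ge0$, the isoperimetric profile $I$ of $M$ is concave \cite{Bay}, and hence subadditive. Also $I(|\Omega\cap B_r|)\le L$, because some $B_s$ with $s\le r$ has volume $|\Omega\cap B_r|$. Therefore
\[
|\Sigma|=I(|\Omega|)\le P(\Omega\setminus B_r)+L\le|\Sigma|-|\Sigma\cap B_r|+2L .\qedhere
\]
\end{proof}

\section{The first Betti number of hypersurfaces of index one}\label{sec:betti}

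A vector field on a closed manifold $\Sigma$ is \emph{harmonic} if its dual $1$-form is. These fields form a space of dimension $b_1(\Sigma)$ and satisfy Bochner's formula
\begin{equation}\label{eq:bochner}
\int_\Sigma|\nabla X|^2=-\int_\Sigma\Ric(X,X).
\end{equation}
The next result is intrinsic. It converts a large space of harmonic fields into one function with small support.

\begin{proposition}\label{prop:harmonic}
Let $\Sigma^n$ be a closed connected Riemannian manifold and $\mu$ an absolutely continuous probability measure on $\Sigma$. Let $W\ge0$ be a bounded function with $\int_\Sigma W>0$, and suppose that
\begin{equation}\label{eq:hyp}
\int_\Sigma|\nabla X|^2\le\int_\Sigma W|X|^2\qquad\text{for every harmonic field }X .
\end{equation}
For each $0<\eps\le1/e$ there is $b_0=b_0(n,\eps)$ such that, if $b_1(\Sigma)\ge b_0$, some Lipschitz function $\phi\ge0$ satisfies
\[
\mu(\{\phi>0\})\le\eps,\qquad\int_\Sigma|\nabla\phi|^2<C(n)\log(1/\eps)\int_\Sigma W\phi^2 .
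\]
\end{proposition}

\begin{proof}
Let $X_1,\dots,X_b$ be a basis of harmonic fields. Let $Z(x)$ be the $b\times n$ matrix of their components in an orthonormal basis of $T_x\Sigma$. Where $Z\ne0$, the Tai map of the appendix defines
\[
\Psi=T(Z)=\frac{(\langle X_i,X_j\rangle)_{ij}}{|(\langle X_i,X_j\rangle)_{ij}|},
\]
a smooth map into the unit sphere of the space of symmetric matrices. The zero set of a nontrivial harmonic field has measure zero \cite{Bar}. By Proposition~\ref{prop:tai}, we can therefore choose the basis so that
\begin{equation}\label{eq:balanced}
\Bigl|\int_\Sigma\Psi\,d\mu\Bigr|^2\le\frac nb .
\end{equation}
The same proposition gives $|Z|^2|\nabla\Psi|^2\le4n|\nabla Z|^2$, where $|\nabla Z|^2=\sum_i|\nabla X_i|^2$.

Let $S$ be a standard Gaussian vector in the space of symmetric matrices. Then $z(x)=\langle S,\Psi(x)\rangle$ is a standard Gaussian variable at every point where $Z\neq0$. With $\tau^2=2\log(1/\eps)$, consider the test functions
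\[
\phi_S=|Z|\,(z-\tau)_+ ,
\]
extended by zero where $Z=0$. They are Lipschitz. Put $p=\Prob(z>\tau)$ and $q=\E(z-\tau)_+^2$, which depend only on $\eps$. The usual bounds for the Gaussian tail give
\[
2p\le\eps,\qquad q\ge\tau^{-2}\,\Prob(z>\tau+1/\tau)\ge c\tau^{-2}p .
\]

We first average the energy. As $|\Psi|=1$, the centred Gaussian vector $\nabla z(x)$ is independent of $z(x)$. Hence
\[
\E|\nabla\phi_S|^2=q\,|\nabla|Z||^2+p\,|Z|^2|\nabla\Psi|^2\le C\tau^2q\,|\nabla Z|^2 .
\]
Summing \eqref{eq:hyp} over the basis, we obtain
\begin{equation}\label{eq:energy}
\E\int_\Sigma|\nabla\phi_S|^2\le C\tau^2q\int_\Sigma W|Z|^2 .
\end{equation}

Next we study the size of the support, $Y=\mu(\{z>\tau\})$, whose mean is $p$. The correlation of $z(x)$ and $z(y)$ is $t=\langle\Psi(x),\Psi(y)\rangle\in[0,1]$. Expand the characteristic function of $(\tau,\infty)$ in orthonormal Hermite polynomials, with coefficients $a_k$. The covariance of the events $\{z(x)>\tau\}$ and $\{z(y)>\tau\}$ is then $\sum_{k\ge1}a_k^2t^k\le t$. Integrating in $x$ and $y$ and using \eqref{eq:balanced}, we see that $Y$ has variance at most $n/b$. So the event $\mathcal G=\{Y\le2p\}$ fails with probability at most $n/(bp^2)$.

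Since $\E z^4=3$, the Cauchy--Schwarz inequality gives, at almost every point,
\[
\E\bigl[1_{\mathcal G}\,\phi_S^2\bigr]\ge\Bigl(q-\sqrt{3n/(bp^2)}\Bigr)|Z|^2\ge\frac q2|Z|^2 ,
\]
provided $b\ge b_0=12n/(pq)^2$. Multiply by $W$ and integrate. As $\int_\Sigma W|Z|^2>0$, comparison with \eqref{eq:energy} shows that $\phi_S$ has the required properties for some $S\in\mathcal G$.
\end{proof}

\begin{theorem}\label{thm:density}
Let $M^{n+1}$, $n\ge3$, be a closed manifold of nonnegative sectional curvature. Let $\Sigma\to M$ be a closed connected two-sided immersed hypersurface of constant mean curvature, with $\Ind(\Sigma)\le1$ and density at most $\Theta$. Then $b_1(\Sigma)\le C(n,\Theta)$.
\end{theorem}

Together with Proposition~\ref{prop:examples}, this gives the following result.

\begin{corollary}\label{cor:main}
In a closed manifold $M^{n+1}$, $n\ge3$, of nonnegative sectional curvature, every min-max hypersurface and every isoperimetric hypersurface satisfies $b_1(\Sigma)\le C(n)$.
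\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The constants may now depend on $\Theta$. The Gauss equation gives
\begin{equation}\label{eq:gauss}
\Ric\ge HA-A^2 .
\end{equation}
If $\Sigma$ is stable, then $\Q(1)\ge0$ forces $A=0$. In that case $\Ric\ge0$ and $b_1(\Sigma)\le n$. So we assume that $\Ind(\Sigma)=1$.

\textbf{Claim 1}: \emph{There is a ball $B_{\rho_1}(p_1)$, with $\rho_1\le3\delta_M$ and $|H|\le C/\rho_1$, such that}
\begin{equation}\label{eq:claim1}
\Q(f)\ge-C\rho_1^{-2}\int_{\Sigma\cap B_{\rho_1}(p_1)}f^2\qquad\text{for all }f .
\end{equation}

Sufficiently small balls of $M$ meet $\Sigma$ in stable sets, while $\Sigma$ itself is unstable. So there is $r\le\delta_M$ such that $\Sigma\cap B_r(x)$ is stable for every $x$ and some $\Sigma\cap B_{2r}(p_1)$ is unstable. By Bishop--Gromov there are functions $\chi_i$ on $M$, supported in balls of radius $r$, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le Cr^{-2}$. Then \eqref{eq:IMS} gives
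\begin{equation}\label{eq:global}
\Q(f)\ge-Cr^{-2}\int_\Sigma f^2 .
\end{equation}
Taking $f=1$ and using $V\ge H^2/n$, we get $|H|\le C/r$.

Let $\vartheta$ be $\pi/2$ on $B_{2r}(p_1)$ and $0$ outside $B_{3r}(p_1)$, with $|\nabla\vartheta|\le C/r$. As the index is one, $\Q(f\cos\vartheta)\ge0$. Applying \eqref{eq:global} to $f\sin\vartheta$ and using \eqref{eq:IMS} once more, we obtain \eqref{eq:claim1} with $\rho_1=3r$.

\textbf{Claim 2}: \emph{The image of $\Sigma$ lies in a ball $B_{\rho_2}(p_2)$ with $\rho_2\le2\delta_M$ and $|H|\le C/\rho_2$.}

If $H=0$ we take $\rho_2=2\delta_M$. Otherwise put $s=\sqrt{2n}/|H|$, and let $j=j(n,\Theta)$ be an integer to be fixed. If $js>\delta_M$ we again take $\rho_2=2\delta_M$, so suppose $js\le\delta_M$.

For $x$ in the image of $\Sigma$, let $m(t)=|\Sigma\cap B_t(x)|>0$. By Lemma~\ref{lm:iso} and the coarea formula,
\[
s\,m'(t)\ge c\,v(x,s)^{1/n}m(t)^{1-1/n}
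\]
for almost every $t\le s$ such that $m(t)\le\eps_0v(x,s)$. Integrating, $m(s)\ge c\,v(x,s)$.

Suppose that $\Sigma\cap B_{js}(x)$ is stable. Since $V\ge2s^{-2}$, a linear cutoff between the radii $is$ and $(i+1)s$ shows that $m((i+1)s)\ge2m(is)$ for $1\le i<j$. Thus
\[
c\,2^{j-1}v(x,s)\le m(js)\le\Theta j^{n+1}v(x,s),
\]
which is false if $j$ is chosen large. So all the sets $\Sigma\cap B_{js}(x)$ are unstable, and any two of them meet. This proves Claim 2 with $\rho_2=2js$.

We can now finish the proof. A trace-free symmetric endomorphism $B$ satisfies $B^2\le\frac{n-1}n|B|^2$. Applied to $A-\frac Hn\,\mathrm{Id}$, this and \eqref{eq:gauss} give
\[
\Ric\ge-\bigl(1-\tfrac1{2n}\bigr)V-CH^2 .
\]
Let $X$ be harmonic. Using \eqref{eq:bochner}, then \eqref{eq:claim1} with $f=|X|$, and $|\nabla|X||\le|\nabla X|$, we get
\[
\int_\Sigma|\nabla X|^2\le\bigl(1-\tfrac1{2n}\bigr)\int_\Sigma|\nabla X|^2+C\rho_1^{-2}\int_{\Sigma\cap B_{\rho_1}(p_1)}|X|^2+CH^2\int_\Sigma|X|^2 .
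\]
By Claim 2, \eqref{eq:hyp} therefore holds with
\[
W=C\sum_{i=1}^2\rho_i^{-2}\,1_{B_{\rho_i}(p_i)} .
\]

Let $\mu$ be the average of the normalized area measures of the two sets $\Sigma\cap B_{2\rho_i}(p_i)$. Suppose that $b_1(\Sigma)\ge b_0(n,\eps)$, and let $\phi$ be given by Proposition~\ref{prop:harmonic}. The density hypothesis implies
\[
|\{\phi>0\}\cap B_{2\rho_i}(p_i)|\le C\eps\,v(p_i,\rho_i),\qquad i=1,2 .
\]
Both radii satisfy \eqref{eq:scale} with $K=C$. For small $\eps$, Lemma~\ref{lm:FK} gives
\[
\int_\Sigma|\nabla\phi|^2<C\log(1/\eps)\int_\Sigma W\phi^2\le C\eps^{2/n}\log(1/\eps)\int_\Sigma|\nabla\phi|^2 .
\]
This is impossible for a suitable $\eps=\eps(n,\Theta)$. Hence $b_1(\Sigma)<b_0(n,\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Proposition~\ref{prop:examples}, Theorem~\ref{thm:density} applies to each component of $\Sigma$ with $\Theta=C(n)$. It remains to count the components. If $H\ne0$, every component is unstable, so there is only one. If $H=0$, a component has zero perimeter in $\Sigma$, so Lemma~\ref{lm:iso} with $\rho=\delta_M$ shows that its area exceeds $\eps_0v(p,\delta_M)$. The total area is at most $Cv(p,\delta_M)$, so there are at most $C$ components.
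\end{proof}

\section{The case of hypersurfaces in four-manifolds}\label{sec:four}

When $n=3$, the Faber--Krahn inequality can be obtained intrinsically, after a conformal change. No density bound is then needed, and the ambient manifold need not be complete.

Recall that $M^4$ has \emph{nonnegative $2$-intermediate Ricci curvature} if
\[
\overline K(e,e')+\overline K(e,e'')\ge0
\]
for every orthonormal triple $e,e',e''$, where $\overline K$ is the sectional curvature. This condition follows from $\overline K\ge0$ and implies $\bRic\ge0$. By \cite{MRS}, the next theorem fails if only $\bRic>0$ is assumed.

\begin{theorem}\label{thm:four}
There is a universal constant $C$ with the following property. Let $M^4$ have nonnegative $2$-intermediate Ricci curvature, and let $\Sigma\to M$ be a closed connected two-sided immersed hypersurface with $\Ind(\Sigma)\le1$. Then $b_1(\Sigma)\le C$.
\end{theorem}

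\begin{remark}
The mean curvature is arbitrary. In particular, the theorem covers both minimal hypersurfaces of index one and volume-preserving stable hypersurfaces of constant mean curvature.
\end{remark}

\begin{proof}
The Gauss equation \eqref{eq:gauss} remains valid under this curvature hypothesis. The principal curvatures satisfy $|\kappa_1(\kappa_2+\kappa_3)|\le|A|^2/\sqrt2$, and so
\begin{equation}\label{eq:ric3}
\Ric\ge-\beta V,\qquad V\ge0,\qquad\text{with }\beta=\tfrac34 .
\end{equation}
If $V\equiv0$, then $b_1(\Sigma)\le3$. Otherwise $\Q(1)<0$, and the equation
\begin{equation}\label{eq:logistic}
\Delta u+Vu=u^{1+2\beta}
\end{equation}
has a smooth positive solution. Indeed, a small multiple of the first eigenfunction of the Jacobi operator is a subsolution, and a large constant is a supersolution.

Let $g$ be the induced metric and $dv$ its volume measure. Put $\varphi=\beta\log u$, and consider the metric $\tilde g=e^{2\varphi}g$ with the measure $dm=e^{2\varphi}dv=e^{-\varphi}dv_{\tilde g}$. Changes of this kind are used in \cite{CMT} to turn spectral Ricci bounds into pointwise ones. For every function $f$,
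\begin{equation}\label{eq:invariance}
\int_\Sigma|\tilde\nabla f|_{\tilde g}^2\,dm=\int_\Sigma|\nabla f|^2\,dv .
\end{equation}
By the formulas for a conformal change in dimension three, the Bakry--\'Emery tensor of effective dimension $6$ is
\[
\widetilde{\Ric}+\tilde\nabla^2\varphi-\tfrac13\,d\varphi\otimes d\varphi=\Ric-(\Delta\varphi)\,g-\tfrac43\,d\varphi\otimes d\varphi .
\]
From \eqref{eq:logistic}, $-\Delta\varphi=\beta V-\beta e^{2\varphi}+\frac43|\nabla\varphi|^2$. Hence \eqref{eq:ric3} shows that this tensor is at least $-\frac34\tilde g$.

From now on, balls $\tilde B_r$ and the distance $\tilde d$ refer to $\tilde g$. The weighted Bishop--Gromov theorem \cite{Qian} shows that $m$ is doubling at bounded scales and that
\begin{equation}\label{eq:growth}
m(\tilde B_R(x))\le Ce^{hR}\,m(\tilde B_1(x)),\qquad h=\tfrac{\sqrt{15}}2<1.94 .
\end{equation}

\textbf{Claim}: \emph{For a universal $R$, some ball $\tilde B_R(p)$ is unstable.}

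Choose $p$ so that the $m$-average of $u^2$ over $\tilde B_1(p)$ is at least half the supremum of such averages. Cover $\tilde B_R(p)$ by unit balls whose centres are $1$-separated. By doubling and \eqref{eq:growth},
\[
\int_{\tilde B_R(p)}u^2\,dm\le Ce^{hR}\int_{\tilde B_1(p)}u^2\,dm .
\]
Let $\theta=0.98$ and $\zeta=(e^{-\theta\tilde d(p,\cdot)}-e^{-\theta R})_+$. On $\tilde B_R(p)$,
\[
|\tilde\nabla\zeta|_{\tilde g}^2=\theta^2(\zeta+e^{-\theta R})^2\le\theta\zeta^2+Ce^{-2\theta R},
\]
and $\zeta\ge\frac14$ on $\tilde B_1(p)$ if $R$ is large. Integrating by parts and using \eqref{eq:logistic}, we get
\[
\Q(u\zeta)=\int_\Sigma u^2\bigl(|\tilde\nabla\zeta|_{\tilde g}^2-\zeta^2\bigr)dm\le\Bigl(-\frac{1-\theta}{16}+Ce^{(h-2\theta)R}\Bigr)\int_{\tilde B_1(p)}u^2\,dm .
\]
Since $h<2\theta$, this is negative for a universal $R$. The claim follows.

Put $B=\tilde B_{R+1}(p)$. Let $\vartheta$ be $\pi/2$ on $\tilde B_R(p)$ and $0$ outside $B$, with $|\tilde\nabla\vartheta|_{\tilde g}\le\pi/2$. As the index is one, $\Q(f\cos\vartheta)\ge0$ for every $f$. As $u$ is a positive solution of \eqref{eq:logistic}, we also have $\Q(f)\ge-\int_\Sigma f^2\,dm$ for every $f$. So \eqref{eq:IMS} yields
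\[
\Q(f)\ge-4\int_Bf^2\,dm .
\]
Take $f=|X|$ with $X$ a harmonic field of $g$. By \eqref{eq:bochner} and \eqref{eq:ric3},
\[
\int_\Sigma|\nabla X|^2\,dv\le\frac34\int_\Sigma|\nabla X|^2\,dv+3\int_B|X|^2\,dm .
\]
Thus \eqref{eq:hyp} holds with $W=12\,e^{2\varphi}1_B$.

Let $\mu$ be the restriction of $m$ to $B$, normalized to mass one. The Bakry--\'Emery bound gives doubling and a Poincar\'e inequality at bounded scales, and hence a Sobolev--Poincar\'e inequality on $B$ \cite{SC}. In view of \eqref{eq:invariance}, there are universal constants $k>2$ and $C$ such that
\[
\Bigl(\int\Bigl|\phi-\int\phi\,d\mu\Bigr|^kd\mu\Bigr)^{2/k}\le\frac C{m(B)}\int_\Sigma|\nabla\phi|^2\,dv .
\]
If $\mu(\{\phi\ne0\})\le\eps\le\frac12$, the mean can be dropped at the cost of changing $C$. H\"older's inequality then gives
\[
\int_\Sigma W\phi^2\,dv\le C\eps^{1-2/k}\int_\Sigma|\nabla\phi|^2\,dv .
\]
For a small universal $\eps$ this contradicts the conclusion of Proposition~\ref{prop:harmonic}. Therefore $b_1(\Sigma)<b_0(3,\eps)$.
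\end{proof}

\section*{Appendix: The Tai map}

Give the spaces of real matrices the Euclidean product $\langle P,P'\rangle=\tr P^tP'$. For a nonzero $b\times n$ matrix $Z$, define
\[
T(Z)=\frac{ZZ^t}{|ZZ^t|} .
\]
For $n=1$ this induces the Tai embedding \cite{Tai} of $\mathbb{RP}^{b-1}$. Part (iii) below is the balancing by linear transformations of Bourguignon, Li and Yau \cite{BLY} and Forster \cite{For}, written for matrices.

\begin{proposition}\label{prop:tai}
The map $T$ has the following properties.
\begin{enumerate}[(i)]
\item $T(ZO)=T(Z)$ for $O\in O(n)$, and $0\le\langle T(Z),T(Z')\rangle\le1$.
\item $|dT_Z(Y)|\le2\sqrt n\,|Y|/|Z|$.
\item Let $Z$ be a measurable $b\times n$ matrix function on a probability space with measure $\mu$. Suppose that $\mu(\{Z^ta=0\})=0$ for every nonzero $a\in\R^b$. Then there is $G\in GL(b,\R)$ such that $|\int T(GZ)\,d\mu|^2\le n/b$.
\end{enumerate}
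\end{proposition}

\begin{proof}
The matrix $ZZ^t$ is positive semidefinite, which gives (i). It has rank at most $n$, so $|ZZ^t|\ge|Z|^2/\sqrt n$. Together with $|YZ^t+ZY^t|\le2|Y||Z|$, this gives (ii).

For (iii), consider the function
\[
F(P)=\int\log\frac{\tr(PZZ^t)}{|Z|^2}\,d\mu
\]
on positive definite matrices of determinant one. By the hypothesis and compactness of the sphere, there is $0<\delta<1$ such that $\mu(\{|Z^ta|^2<\delta|Z|^2\})\le\frac1{2b}$ for every unit vector $a$. Let $\lambda_1$ and $\lambda_b$ be the largest and smallest eigenvalues of $P$, so that $\log\lambda_b\ge-(b-1)\log\lambda_1$. The integrand is at least $\log\lambda_b$ almost everywhere, and at least $\log(\delta\lambda_1)$ on a set of measure at least $1-\frac1{2b}$. Hence
\[
F(P)\ge\bigl(1-\tfrac1{2b}\bigr)\log(\delta\lambda_1)+\tfrac1{2b}\log\lambda_b\ge\tfrac12\log\lambda_1+\log\delta .
\]
So $F$ attains its minimum, at some $P=G^2$ with $G$ symmetric. Put $Z'=GZ$. Differentiating $F(Ge^{tB}G)$ at $t=0$, for $B$ symmetric and trace-free, gives
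\[
\int\frac{Z'Z'^t}{|Z'|^2}\,d\mu=\frac1b\,\mathrm{Id}.
\]
Therefore $0\le\int T(Z')\,d\mu\le\frac{\sqrt n}b\,\mathrm{Id}$ as quadratic forms, and (iii) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACS} L.~Ambrozio, A.~Carlotto and B.~Sharp, \emph{Comparing the Morse index and the first Betti number of minimal hypersurfaces}, J. Differential Geom. 108 (2018).

\bibitem{Bar} C.~B\"ar, \emph{On nodal sets for Dirac and Laplace operators}, Comm. Math. Phys. 188 (1997).

\bibitem{Bay} V.~Bayle, \emph{A differential inequality for the isoperimetric profile}, Int. Math. Res. Not. (2004).

\bibitem{BLY} J.-P.~Bourguignon, P.~Li and S.-T.~Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. 69 (1994).

\bibitem{Bre} S.~Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{Can} R.~Caniato, \emph{Topology, Morse index, and area of minimal surfaces in three-manifolds}, arXiv:2609.32001.

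\bibitem{CMT} G.~Carron, I.~Mondello and D.~Tewodrose, \emph{Kato meets Bakry--\'Emery}, preprint (2023).

\bibitem{For} J.~Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. 65 (2002).

\bibitem{Gro} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981).

\bibitem{KK} T.~Kajigaya and K.~Kunikawa, \emph{Index estimate by first Betti number of minimal hypersurfaces in compact symmetric spaces}, arXiv:2410.11585.

\bibitem{LOT} J.~R.~Lee, S.~Oveis Gharan and L.~Trevisan, \emph{Multiway spectral partitioning and higher-order Cheeger inequalities}, J. ACM 61 (2014).

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982).

\bibitem{LRTV} A.~Louis, P.~Raghavendra, P.~Tetali and S.~Vempala, \emph{Many sparse cuts via higher eigenvalues}, Proc. STOC (2012).

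\bibitem{MRS} D.~Maximo, P.~Reiser and D.~Semola, \emph{Ricci curvature and minimal hypersurfaces with large Betti numbers}, arXiv:2507.17305.

\bibitem{Neves} A.~Neves, \emph{New applications of min-max theory}, Proc. ICM Seoul (2014).

\bibitem{Qian} Z.~Qian, \emph{Estimates for weighted volumes and applications}, Quart. J. Math. Oxford 48 (1997).

\bibitem{Ros} A.~Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. 74 (2006).

\bibitem{SC} L.~Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.

\bibitem{Savo} A.~Savo, \emph{Index bounds for minimal hypersurfaces of the sphere}, Indiana Univ. Math. J. 59 (2010).

\bibitem{Song} A.~Song, \emph{Morse index, Betti numbers and singular set of bounded area minimal hypersurfaces}, Duke Math. J. 172 (2023).

\bibitem{Tai} S.-S.~Tai, \emph{Minimum imbeddings of compact symmetric spaces of rank one}, J. Differential Geom. 2 (1968).

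\bibitem{TU} F.~Torralbo and F.~Urbano, \emph{Index of compact minimal submanifolds of the Berger spheres}, arXiv:2110.08027.

\bibitem{White} B.~White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).

\bibitem{Zhou} X.~Zhou, \emph{Min-max hypersurface in manifold of positive Ricci curvature}, J. Differential Geom. 105 (2017).

\end{thebibliography}

\end{document}
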